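\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title{Weak convergence of arbitrary order for white noise driven SPDEs with applications to\\ Monte Carlo methods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct explicit weak approximations of arbitrarily high order for stochastic partial differential equations with smooth Lipschitz coefficients and multiplicative space-time white noise, and for stochastic Volterra equations with arbitrarily small Hurst index. As a consequence, expectations of smooth functions of the solution can be computed with root mean square error $\eps$ at cost $O(\eps^{-2-\delta})$ for every $\delta>0$, however small the H\"older exponent of the solution is. For the stochastic heat equation the standard multilevel Monte Carlo bound is $\eps^{-4}$. We also treat Banach space valued expectations and densities, and we show that the exponent $2$ is optimal.
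\end{abstract}

\tableofcontents

\section{Introduction}

This article is about the cost of computing expectations of solutions of stochastic partial differential equations (SPDEs). With exact samples, the Monte Carlo method would reach accuracy $\eps$ at cost $\eps^{-2}$. When the solution is rough, discretisations converge slowly and the known cost bounds are much larger. Our main result (Theorem~\ref{thm:weak} in Section~\ref{sec:weak}) provides weak approximations of every order for a large class of such equations and thereby removes almost all of this loss.

We first describe the result in the standard test case. Let $\T=\R/\mathbb{Z}$, let $u_0\in C^2(\T)$, let $b,\sigma\colon\R\to\R$ be smooth functions whose derivatives of all orders $\geq1$ are bounded, and let $u$ be the mild solution of
\begin{equation}\label{eq:she}
\partial_tu=\partial_x^2u+b(u)+\sigma(u)\dot W,\qquad u(0,\cdot)=u_0,
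\end{equation}
where $\dot W$ is a space-time white noise on $[0,1]\times\T$. We charge one unit of cost for an arithmetic operation or comparison, for a uniformly distributed random number, and for an evaluation of an elementary function, of $b,\sigma,u_0,u_0''$, or of the test function $\varphi$. By $\|\varphi\|_m$ we denote the $C^m_b$-norm (see Subsection~\ref{sec:notation}).

\begin{theorem}\label{thm:intro}
In the above setting, for every $\delta>0$ there are $m\in\N$ and $C<\infty$ with the following property. For all $L\in\N$, all distinct $z_1,\dots,z_L\in[0,1]\times\T$, and all $\eps\in(0,1)$ there is an explicit randomised algorithm $\mathcal A$ of expected cost at most
\begin{equation}
C\,L^{C}\,\eps^{-2-\delta}
\end{equation}
such that every $\varphi\colon\R^L\to\R$ with $\|\varphi\|_m\leq1$ satisfies
\begin{equation}
\Bigl(\E\bigl|\mathcal A(\varphi)-\E\,\varphi\bigl(u(z_1),\dots,u(z_L)\bigr)\bigr|^2\Bigr)^{1/2}\leq\eps .
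\end{equation}
The statement becomes false if $2+\delta$ is replaced by a number smaller than $2$.
\end{theorem}

Theorem~\ref{thm:intro} is deduced in Section~\ref{sec:mc} from Theorem~\ref{thm:weak}. The latter applies to general Volterra equations in space and time. Its only analytic assumption on the Green's function is slightly more integrability than is needed for the equation to make sense. It covers stochastic wave equations in one dimension, fourth order parabolic equations in dimensions up to three, and rough stochastic Volterra equations (Subsection~\ref{sec:examples}). It also yields essentially the Monte Carlo rate $1-1/p$ for test functions with values in a Banach space of type $p$ (Corollary~\ref{cor:mc}), and the cost $\eps^{-2-\delta}$ for approximating a smooth density in Sobolev and H\"older norms (Corollary~\ref{cor:density}).

Our starting point is the work of Cox, Hutzenthaler, Jentzen, van Neerven, \& Welti~\cite{CHJNW}. They analyse the multilevel Monte Carlo method of Heinrich~\cite{Heinrich} and Giles~\cite{Giles} for Banach space valued processes. In \cite[Corollary~5.15]{CHJNW} the resulting rate is limited by the temporal H\"older exponent of the process, which is $1/4$ for \eqref{eq:she}. It is natural to ask whether roughness really prevents the Monte Carlo rate. Standard schemes for \eqref{eq:she} with mesh width $h$ and time step $h^2$ cost $h^{-3}$ per sample. Their strong error is of order $h^{1/2}$ (Gy\"ongy~\cite{Gyongy}), and no better use can be made of the same noise increments (Davie \& Gaines~\cite{DG}). The weak rates proved under various hypotheses by Debussche~\cite{Debussche}, Conus, Jentzen, \& Kurniawan~\cite{CJK}, and Br\'ehier \& Debussche~\cite{BD} correspond to a bias of order essentially $h$. These rates give the cost $\eps^{-5}$ for the plain and $\eps^{-4}$ for the multilevel Monte Carlo method. Better rates of a fixed order are known for additive noise \cite{DGK} and for trace class noise \cite{HS}; see also \cite{KNSV} for recent work on multilevel methods in Banach spaces.

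For stochastic ordinary differential equations, arbitrary weak order is achieved by extrapolation (Talay \& Tubaro~\cite{TT}), by cubature (Lyons \& Victoir~\cite{LV}), and by random grids (Alfonsi \& Bally~\cite{AB}). Bayer \& Teichmann~\cite{BT} extend cubature to SPDEs with finitely many Brownian motions and spatially smooth coefficients. We are not aware of an earlier method of arbitrary weak order for \eqref{eq:she}.

Our scheme uses no mesh. It replaces the white noise by finitely many point masses with random signs, located at random nodes in space-time. The nodes are generated backwards in time by a branching process which adds nodes wherever the Green's function of a later node is large. Each node is weighted by the inverse of the local intensity. We then keep each node with probability $1/k$ and multiply its weight by $k$. Formally, white noise corresponds to $k=0$, and we extrapolate to this value from $k=1,\dots,J$. The proof rests on three observations: the scheme stays stable for very large $k$; on a short time interval its transition operator is almost a polynomial in $k$ of bounded degree; and a polynomial which is bounded on a long interval has small derivatives.

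Several ingredients have a history. The nodes form a time-reversed Hawkes process in the cluster representation of Hawkes \& Oakes~\cite{HO}. Random grids with importance weights appear in unbiased simulation \cite{HTT}. Deliberately enlarging a sampling error in order to extrapolate it away is the idea of the SIMEX method in statistics \cite{CS}, and extrapolation in the number of particles is used for mean field equations in \cite{CST}.

The result has limits. It needs smooth, globally Lipschitz coefficients and a computable Green's function. It does not cover multiplicative noise which is correlated in space, nor the general Lipschitz path functionals of \cite{CHJNW}. We do not track the constants and make no claim about efficiency at moderate accuracies.

\subsection{Notation}\label{sec:notation}

The symbol $|\cdot|$ stands for the Euclidean norm of a vector and the operator norm of a matrix. For a finite set $V$ with $\#V$ elements we equip $(\R^d)^V$ with the norm $|x|=\max_{z\in V}|x(z)|$. For $m,q\in\N_0$ and a $C^m$-function $F$ from $(\R^d)^V$ to a Banach space we put
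\begin{equation}
\|F\|_{m,q}=\max_{0\leq j\leq m}\,\sup_x\,(1+|x|)^{-q}\,\|D^jF(x)\|,\qquad\|F\|_m=\|F\|_{m,0},
\end{equation}
where $\|D^jF(x)\|$ is the norm of a $j$-linear map. The letter $\Delta$ denotes the forward difference in the variable $k$, that is, $\Delta f(k)=f(k+1)-f(k)$.

\section{Approximations based on random nodes}\label{sec:nodes}

\subsection{Setting}\label{sec:setting}

Let $d\in\N$, $\eta\in(0,1]$, and $c\in[1,\infty)$. Let $(S,\nu)$ be a standard Borel probability space, let $Z=[0,1]\times S$, let $\mu$ be the product of Lebesgue measure and $\nu$, and write $t(z)$ for the first coordinate of $z\in Z$. Let $\rho\colon Z^2\to[0,\infty)$ and $K_1,K_2\colon Z^2\to\R^{d\times d}$ be measurable, put $\bar\rho(z,w)=\rho(z,w)\one_{\{t(w)<t(z)\}}$, and assume for all $z,w\in Z$ that
\begin{equation}\label{eq:kernel}
\int\rho(z,\cdot)\,\dd\mu=1,\qquad
\int\rho(z,\cdot)^{1+\eta}\,\dd\mu\leq c,\qquad
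|K_1(z,w)|+|K_2(z,w)|^2\leq c\,\bar\rho(z,w).
\end{equation}
Let $g\colon Z\to\R^d$ be bounded and measurable. Let $b,\sigma\colon Z\times\R^d\to\R^d$ be measurable and smooth in the second variable. We assume that $b(\cdot,0)$, $\sigma(\cdot,0)$, and all derivatives of $b$ and $\sigma$ of order $\geq1$ in the second variable are bounded. We call these bounds, together with $d,\eta,c$, and $\sup|g|$, the \emph{data}.

Let $W$ be a white noise on $(Z,\mu)$ and let $u$ be the predictable solution of
\begin{equation}\label{eq:volterra}
u(z)=g(z)+\int K_1(z,w)\,b(w,u(w))\,\mu(\dd w)+\int K_2(z,w)\,\sigma(w,u(w))\,W(\dd w)
\end{equation}
with bounded second moments. By H\"older's inequality, all measurable $f\colon[0,1]\to[0,1]$ satisfy
\begin{equation}\label{eq:holder}
\int\rho(z,w)f(t(w))\,\mu(\dd w)\leq c\,\Bigl(\int_0^1f(s)\,\dd s\Bigr)^{\eta/2}.
\end{equation}
Hence the usual Picard iteration (see \cite{Walsh}, and \cite{Chong} for measurable kernels) is a contraction for the norm $\sup_ze^{-\beta t(z)}\|u(z)\|_{L^p(\P)}$ if $\beta$ is large. So $u$ exists, it is unique up to modification, and $\sup_z\E|u(z)|^p$ is bounded in terms of $p$ and the data for every $p\geq2$.

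\subsection{The scheme}\label{sec:scheme}

Fix $J,L,n\in\N$ with $n\geq\max\{2,L\}$ and distinct \emph{targets} $z_1,\dots,z_L\in Z$. We abbreviate $u(\z)=(u(z_1),\dots,u(z_L))$, and likewise for other fields. Put
\begin{equation}
N=(2c)^{1/\eta}\,n^{3+3/\eta},\qquad
\kappa(z,w)=n^3\bar\rho(z,w)\,\one_{\{n^3\bar\rho(z,w)>N\}} .
\end{equation}
By \eqref{eq:kernel} we have
\begin{equation}\label{eq:subcritical}
\int\kappa(z,\cdot)\,\dd\mu\leq c\,n^{3(1+\eta)}N^{-\eta}=\tfrac12 .
\end{equation}

\emph{Nodes.} Consider the following branching process, independent of $W$. Generation $0$ consists of the targets and of a Poisson process with intensity $N\mu$. Every point $z$ has, independently, a Poisson process of children with intensity $\kappa(z,\cdot)\mu$. Let $V$ be the set of all points of all generations. The elements of $\Pi=V\setminus\{z_1,\dots,z_L\}$ are called \emph{nodes}. Almost surely their times are distinct and lie in $(0,1)$. For $s\in[0,1]$ we put
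\[
\Pi_s=\{w\in\Pi\colon t(w)>s\},\qquad V_s=\{z_1,\dots,z_L\}\cup\Pi_s .
\]

\emph{Weights.} For $w\in Z$ let
\begin{equation}
\lambda(w)=N+\sum_{z\in V}\kappa(z,w),\qquad v(w)=1/\lambda(w).
\end{equation}
These quantities depend only on $w$ and $\Pi_{t(w)}$. The definition of $\kappa$ gives
\begin{equation}\label{eq:small}
\bar\rho(z,w)\,v(w)\leq n^{-3}\qquad\text{for all }z\in V,\ w\in Z.
\end{equation}

\emph{Thinning.} Let $k\geq1$ be a real number. Given $\Pi$, let $\zeta_w,\gamma_w$, $w\in\Pi$, be independent \emph{marks} with $\P(\zeta_w=k)=1/k=1-\P(\zeta_w=0)$ and $\P(\gamma_w=\pm1)=1/2$. Put $\xi_w=v(w)\zeta_w$ and $\xi'_w=\sqrt{v(w)\zeta_w}\,\gamma_w$. Our approximation $U^k\colon V\to\R^d$ is defined by
\begin{equation}\label{eq:scheme}
U^k(z)=g(z)+\sum_{w\in\Pi}\Bigl[K_1(z,w)\,b(w,U^k(w))\,\xi_w+K_2(z,w)\,\sigma(w,U^k(w))\,\xi_w'\Bigr].
\end{equation}
Only nodes earlier than $z$ contribute, so \eqref{eq:scheme} is an explicit recursion.

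Until the end of Section~\ref{sec:weak}, constants $C$ and thresholds $n_0$ depend only on the data, on $J$, and on the exponents appearing in the estimate at hand. They never depend on $n$, $k$, the targets, or the nodes.

\subsection{Properties of the nodes}

\begin{lemma}[Size and compensator]\label{lem:comp}
In the setting of Subsections~\ref{sec:setting} and~\ref{sec:scheme} we have $\E(\#V)^2\leq(24N)^2$. Moreover, every measurable $H$ which is nonnegative or bounded satisfies
\begin{equation}\label{eq:comp}
\E\sum_{w\in\Pi}H(w,\Pi_{t(w)})=\E\int H(w,\Pi_{t(w)})\,\lambda(w)\,\mu(\dd w).
\end{equation}
In particular, $\E\int\lambda\,\dd\mu\leq24N$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:comp}]
Let $V^{(i)}$ be generation $i$ and let $M_i=\#V^{(i)}$. Given the generations up to $i$, the next one is a Poisson process with density $\lambda_{i+1}=\sum_{z\in V^{(i)}}\kappa(z,\cdot)$. Its mass is at most $M_i/2$ by \eqref{eq:subcritical}. Thus $\E M_{i+1}^2\leq\E[M_i^2/4+M_i/2]\leq\frac34\E M_i^2$. Since $\E M_0^2\leq(3N)^2$, the first claim follows from Minkowski's inequality.

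Now attach to each node of generation $i+1$ the family of its descendants. Conditionally on the earlier generations we obtain a marked Poisson process $\mathcal P$, with intensity $\Lambda$, say. The Mecke formula \cite[Theorem~4.1]{LP} states that $\E\sum_{x\in\mathcal P}f(x,\mathcal P)=\int\E f(x,\mathcal P\cup\{x\})\,\Lambda(\dd x)$ for $f\geq0$. Adding a node $w$ together with its descendants does not change $\Pi_{t(w)}$. Therefore \eqref{eq:comp} holds for $H\geq0$ if the sum is restricted to generation $i+1$ and $\lambda$ is replaced by $\lambda_{i+1}$. The same is true for the nodes of generation $0$ with $\lambda_0=N$. Summing over the generations gives \eqref{eq:comp} for $H\geq0$, and the bounded case follows by linearity.
\end{proof}

For the analysis we divide time into the intervals $I_l=((l-1)/n,l/n]$, $l=1,\dots,n$.

\begin{definition}\label{def:regular}
A time $s\in[0,1]$ is called regular if $\#V_s\leq n^J$ and if, for all $z\in V_s$ and all $l$,
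\begin{equation}\label{eq:regular}
\sum_{w\in\Pi_s,\ t(w)\in I_l}\bar\rho(z,w)\,v(w)\leq2\int_{I_l\times S}\bar\rho(z,\cdot)\,\dd\mu+n^{-2}.
\end{equation}
\end{definition}

Regularity of $s$ depends only on $\Pi_s$. The time $1$ is regular, and so is every time after a regular one. Hence the regular times form an interval $[\tau,1]$, where $\tau$ is zero or the time of a node.

\begin{lemma}[Regularity]\label{lem:regular}
In the setting of Subsections~\ref{sec:setting} and~\ref{sec:scheme} we have $\P(\tau>0)\leq CNn^{-J}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:regular}]
List $V$ as $y_1,y_2,\dots$, starting with the targets and continuing with the nodes in order of decreasing time. Fix $i\leq n^J$ and $l\leq n$. Put $f(w)=n^3\bar\rho(y_i,w)v(w)$ if $t(w)\in I_l$ and $i\leq\#V_{t(w)}<n^J$, and $f(w)=0$ otherwise. Then $f(w)$ depends only on $(w,\Pi_{t(w)})$, and $0\leq f\leq1$ by \eqref{eq:small}. The process
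\[
\mathcal E_s=\exp\Bigl(\sum_{w\in\Pi_s}f(w)-\int_{\{t(w)>s\}}(e^{f(w)}-1)\,\lambda(w)\,\mu(\dd w)\Bigr)
\]
is bounded by $\exp(n^J)$ and satisfies
\[
\mathcal E_0=1+\sum_{w\in\Pi}\mathcal E_{t(w)}(e^{f(w)}-1)-\int\mathcal E_{t(w)}(e^{f(w)}-1)\,\lambda(w)\,\mu(\dd w).
\]
So $\E\,\mathcal E_0=1$ by \eqref{eq:comp}. Suppose that $i\leq\#V\leq n^J$ and that \eqref{eq:regular} fails for $s=0$, $z=y_i$, and this $l$. Since $e^f-1\leq2f$, we then have $\mathcal E_0\geq e^n$, which has probability at most $e^{-n}$. Summing over $i$ and $l$ and using Lemma~\ref{lem:comp}, we get $\P(\tau>0)\leq24Nn^{-J}+n^{J+1}e^{-n}$.
\end{proof}

\section{Dependence on the thinning parameter}\label{sec:thinning}

\subsection{Setting}\label{sec:setting2}

We keep the setting of Section~\ref{sec:nodes} and fix a realisation of $\Pi$ and a time $s$. In this section expectations refer to the marks, which take finitely many values. Let $\X_s=(\R^d)^{V_s}$. For $\Gamma\subseteq\Pi_s$, $r\in\R$, and $x\in\X_s$ define $Y=Y_\Gamma(r,x)\in\X_s$ by
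\begin{equation}\label{eq:Y}
Y(z)=x(z)+r\sum_{w\in\Gamma}\Bigl[K_1(z,w)\,b(w,Y(w))\,\xi_w+K_2(z,w)\,\sigma(w,Y(w))\,\xi'_w\Bigr],
\end{equation}
and for $F\colon\X_s\to\R$ put
\begin{equation}
Q^k_\Gamma F(x)=\E\,F(Y_\Gamma(1,x)).
\end{equation}
If all nodes of $\Gamma$ are earlier than all nodes of $\Gamma'$, then $Y_{\Gamma\cup\Gamma'}(1,x)=Y_{\Gamma'}(1,Y_\Gamma(1,x))$, because $\Gamma'$ does not affect the coordinates in $\Gamma$. By independence,
\begin{equation}\label{eq:flow}
Q^k_{\Gamma\cup\Gamma'}=Q^k_\Gamma\,Q^k_{\Gamma'} .
\end{equation}
Finally, let $\ell_0=\lceil12/\eta\rceil$.

\subsection{Stability estimates}

The algorithm only uses $k\leq J$ and $r=1$. The point of the next lemma is that stability persists for much larger values of both parameters.

\begin{lemma}[Stability]\label{lem:stab}
In the setting of Subsection~\ref{sec:setting2}, let $s$ be regular and assume that either
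\begin{itemize}
\item[(a)] $R=1$ and $\Gamma\subseteq\Pi_s$, or
\item[(b)] $R=n^{\eta/6}$ and $\Gamma\subseteq\Pi_s\cap(I_l\times S)$ for some $l$.
\end{itemize}
Let $m,q,\ell\in\N_0$ and $\delta>0$. Then, for all $n\geq n_0$, $k\in[1,n^2]$, and $r\in[0,R]$,
\begin{equation}\label{eq:stab}
\bigl\|\partial_r^\ell\,\E F(Y_\Gamma(r,\cdot))\bigr\|_{m,q+\ell}\leq C\,n^\delta R^{-\ell}\,\|F\|_{m+\ell,q}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:stab}]
For $z\in V_s$ and $w\in\Gamma$ put $a(z,w)=R^2\bar\rho(z,w)v(w)$. Sums over $w$ run over $\Gamma$. By \eqref{eq:small} and \eqref{eq:kernel},
\begin{equation}\label{eq:a}
k\,a(z,w)\leq1,\qquad R\,|K_1(z,w)|\,v(w)+R^2|K_2(z,w)|^2v(w)\leq c\,a(z,w).
\end{equation}

\emph{Step 1: a Gronwall inequality.} In case (a), \eqref{eq:regular} gives $\sum_wa(z,w)\leq3$. Together with \eqref{eq:holder} it also gives, for $\beta>0$,
\[
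\sum_wa(z,w)\,e^{-\beta(t(z)-t(w))}
\leq2e^{\beta/n}\!\int\bar\rho(z,w)\,e^{-\beta(t(z)-t(w))}\mu(\dd w)+\frac1n
\leq2c\,e^{\beta/n}\beta^{-\eta/2}+\frac1n .
\]
In case (b) the same two inequalities give $\sum_wa(z,w)\leq n^{\eta/3}(2c\,n^{-\eta/2}+n^{-2})$, which tends to zero. So in both cases, for every $C_1$ there are $\beta$ and $n_0$ such that for $n\geq n_0$ we have $\sum_wa(z,w)\leq3$ and $C_1\sum_wa(z,w)e^{-\beta(t(z)-t(w))}\leq1/2$. By considering $\max_ze^{-\beta t(z)}y(z)$, we obtain for $y\colon V_s\to[0,\infty)$ and $y_0\geq0$ the implication
\begin{equation}\label{eq:gronwall}
y(z)\leq y_0+C_1\sum_wa(z,w)\,y(w)\ \text{ for all }z
\quad\Longrightarrow\quad\max y\leq2e^\beta y_0 .
\end{equation}

\emph{Step 2: a moment inequality.} Let $p\geq2$ and let $A_w,B_w\in\R^d$ be functions of the marks of the nodes earlier than $w$. We claim that
\begin{equation}\label{eq:moment}
\E\Bigl|R\sum_w\bigl[K_1(z,w)A_w\xi_w+K_2(z,w)B_w\xi_w'\bigr]\Bigr|^p
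\leq C\sum_wa(z,w)\,\E\bigl[|A_w|^p+|B_w|^p\bigr].
\end{equation}
Write $\xi_w=v(w)+v(w)(\zeta_w-1)$. The contribution of the first summand is bounded by $c\sum_wa(z,w)|A_w|$, so it is covered by Jensen's inequality. What remains is a sum of martingale differences $d_w$, ordered by time. Let $\E_w$ denote conditional expectation given the earlier marks. Since $\E\zeta_w^\alpha=k^{\alpha-1}$ for $\alpha>0$, it follows from \eqref{eq:a} that, with $a=a(z,w)$,
\[
\E_w|d_w|^p\leq C\bigl(a^pk^{p-1}|A_w|^p+a^{p/2}k^{p/2-1}|B_w|^p\bigr)\leq C\,a\,\bigl(|A_w|^p+|B_w|^p\bigr).
\]
This holds in particular with $2$ in place of $p$. We insert both bounds in the Burkholder--Rosenthal inequality \cite[Theorem~21.1]{Burkholder},
\[
\E\Bigl|\sum_wd_w\Bigr|^p\leq C\,\E\Bigl(\sum_w\E_w|d_w|^2\Bigr)^{p/2}+C\sum_w\E|d_w|^p ,
\]
and apply Jensen's inequality once more. This proves \eqref{eq:moment}.

\emph{Step 3: derivatives of $Y$.} Put $\theta=r/R\in[0,1]$. From \eqref{eq:moment} with $A_w=\theta\,b(w,Y(w))$ and $B_w=\theta\,\sigma(w,Y(w))$, and from \eqref{eq:gronwall}, we get $\max_z\|Y(z)\|_{L^p}\leq C(1+|x|)$. Now let $\partial$ be a mixed derivative consisting of $i$ derivatives in $\theta$ and $j$ derivatives in $x$ along deterministic directions of norm at most one, where $i+j\geq1$. We show by induction on $i+j$ that, for every $p\geq2$ and $n\geq n_0$,
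\begin{equation}\label{eq:derY}
\max_{z\in V_s}\|\partial Y(z)\|_{L^p}\leq C(1+|x|)^i .
\end{equation}
We have $\partial[\theta\,b(w,Y(w))]=\theta\,Db(w,Y(w))\,\partial Y(w)+\Sigma_w$. If $\partial=\partial_\theta$, then $\Sigma_w=b(w,Y(w))$. Otherwise $|\Sigma_w|$ is bounded by a constant times a sum of products of derivatives of $Y(w)$ of orders between $1$ and $i+j-1$, and each product contains at most $i$ derivatives in $\theta$ altogether. In either case $\|\Sigma_w\|_{L^p}\leq C(1+|x|)^i$, by the induction hypothesis and H\"older's inequality. The same holds for $\sigma$. We apply $\partial$ to \eqref{eq:Y} and use \eqref{eq:moment} to obtain
\[
\E|\partial Y(z)|^p\leq C(1+|x|)^{ip}+C\sum_wa(z,w)\,\E|\partial Y(w)|^p .
\]
Now \eqref{eq:gronwall} gives \eqref{eq:derY}.

\emph{Step 4: conclusion.} Let $j\leq m$. By the chain rule, $\partial_\theta^\ell D_x^j[F(Y)]$, evaluated at directions of norm at most one, is bounded by a sum of at most $C$ terms of the form
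\[
\|F\|_{m+\ell,q}\,(1+|Y|)^q\,|\partial^{(1)}Y|\cdots|\partial^{(h)}Y|,\qquad h\leq m+\ell,
\]
with $\ell$ derivatives in $\theta$ altogether. Since $\#V_s\leq n^J$, every random element $\Theta$ of $\X_s$ satisfies $\|\Theta\|_{L^p}\leq n^{J/p}\max_z\|\Theta(z)\|_{L^p}$. By Step~3 and H\"older's inequality, for $p\geq\max\{2,m+\ell+q\}$ each term has expectation at most $Cn^{J(m+\ell+q)/p}(1+|x|)^{q+\ell}\|F\|_{m+\ell,q}$. We take $p$ large and use $\partial_r=R^{-1}\partial_\theta$ to obtain \eqref{eq:stab}.
\end{proof}

\subsection{Finite differences in the thinning parameter}

\begin{lemma}[One time interval]\label{lem:slab}
In the setting of Subsection~\ref{sec:setting2}, let $s$ be regular, let $\Gamma\subseteq\Pi_s\cap(I_l\times S)$ for some $l$, and let $j\in\N$, $m,q\in\N_0$, $\delta>0$. Then, for $n\geq n_0$ and $1\leq k\leq n^2-j$,
\begin{equation}
\|\Delta^jQ^k_\Gamma F\|_{m,q+j\ell_0}\leq C\,n^{\delta-2j}\,\|F\|_{m+j\ell_0,q}.
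\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:slab}]
Put $\ell=j\ell_0$ and $R=n^{\eta/6}$, so that $R^{-\ell}\leq n^{-2j}$. We may assume $\|F\|_{m+\ell,q}=1$. Let
\[
P(k)=\sum_{i=0}^{\ell-1}\frac1{i!}\,\partial_r^i\,\E F(Y_\Gamma(r,\cdot))\Big|_{r=0}.
\]
By Lemma~\ref{lem:stab}(b) and Taylor's formula, for all $k\in[1,n^2]$,
\begin{equation}\label{eq:poly}
\|P(k)\|_{m,q+\ell}\leq Cn^\delta,\qquad\|Q^k_\Gamma F-P(k)\|_{m,q+\ell}\leq Cn^{\delta-2j}.
\end{equation}

We claim that $P$ is a polynomial in $k$ of degree less than $\ell$. Indeed, $Y_\Gamma(r,x)$ is a smooth function, not depending on $k$, of $x$ and of the variables $r\xi_w,r\xi'_w$, $w\in\Gamma$. Hence $\partial_r^iF(Y_\Gamma(r,x))|_{r=0}$ is a homogeneous polynomial of degree $i$ in the variables $\xi_w,\xi_w'$. For nonnegative integers $\alpha,\beta$, not both zero, we have
\[
\E\bigl[\xi_w^\alpha(\xi_w')^\beta\bigr]=
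\begin{cases}v(w)^{\alpha+\beta/2}\,k^{\alpha+\beta/2-1}&\text{if $\beta$ is even,}\\0&\text{if $\beta$ is odd.}\end{cases}
\]
The claim follows by independence.

Markov's inequality states that a real polynomial $f$ of degree at most $\ell$ satisfies $\sup_I|f'|\leq2\ell^2|I|^{-1}\sup_I|f|$ on every compact interval $I$. By the Hahn--Banach theorem it also holds for polynomials with values in a normed space. We apply it $j$ times on $[1,n^2]$ and find that $\|P^{(j)}\|_{m,q+\ell}\leq Cn^{\delta-2j}$ there. Since $\Delta^jP(k)$ is an average of $P^{(j)}$ over $[k,k+j]$, the second estimate in \eqref{eq:poly} finishes the proof.
\end{proof}

\begin{proposition}[All time intervals]\label{prop:diff}
In the setting of Subsection~\ref{sec:setting2}, let $s$ be regular and let $j,m,q\in\N_0$, $\delta>0$. Then, for $n\geq n_0$ and $1\leq k\leq n^2-j$,
\begin{equation}
\|\Delta^jQ^k_{\Pi_s}F\|_{m,q+j\ell_0}\leq C\,n^{\delta-j}\,\|F\|_{m+j\ell_0,q}.
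\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:diff}]
Let $A_l(k)=Q^k_{\Pi_s\cap(I_l\times S)}$. By \eqref{eq:flow} we have $Q^k_{\Pi_s}=A_1(k)\cdots A_n(k)$. Iterating the rule $\Delta(AB)(k)=\Delta A(k)\,B(k+1)+A(k)\,\Delta B(k)$ gives
\[
\Delta^jQ^k_{\Pi_s}=\sum_{j_1+\dots+j_n=j}\frac{j!}{j_1!\cdots j_n!}\prod_{l=1}^n(\Delta^{j_l}A_l)(k+j_1+\dots+j_{l-1}),
\]
with the factors ordered from left to right. Consider one of these products. Consecutive factors with $j_l=0$ have the same argument $k'$, so by \eqref{eq:flow} they merge into a single operator $Q^{k'}_\Gamma$. This leaves at most $j+1$ such operators and at most $j$ factors with $j_l\geq1$. We estimate the former by Lemma~\ref{lem:stab}(a) with $\ell=0$ and the latter by Lemma~\ref{lem:slab}, both with $\delta/(2j+1)$ in place of $\delta$. The product therefore has norm at most $Cn^{\delta-2j}$ from $\|\cdot\|_{m+j\ell_0,q}$ to $\|\cdot\|_{m,q+j\ell_0}$. The multinomial coefficients sum to $n^j$, and the assertion follows.
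\end{proof}

\section{Weak convergence of arbitrary order}\label{sec:weak}

We use the extrapolation weights $\omega_k=(-1)^{k-1}\binom Jk$, $k=1,\dots,J$. They satisfy $\sum_k\omega_k=1$ and $\sum_k|\omega_k|<2^J$.

\begin{theorem}[Weak error]\label{thm:weak}
In the setting of Subsections~\ref{sec:setting} and~\ref{sec:scheme}, let $m=2J+2+J\lceil12/\eta\rceil$. There is a constant $C$, depending only on $J$ and the data, such that every $C^m$-function $\varphi\colon(\R^d)^L\to\R$ satisfies
\begin{equation}\label{eq:weak}
\Bigl|\E\,\varphi(u(\z))-\sum_{k=1}^J\omega_k\,\E\,\varphi(U^k(\z))\Bigr|\leq C\,n^{3+3/\eta-J}\,\|\varphi\|_m .
\end{equation}
\end{theorem}

The cost of one sample is of order $n^{6+6/\eta}$ for every $J$ (see Subsection~\ref{sec:upper}). So the bias decays faster than any prescribed power of the cost once $J$ is large.

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
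We may assume $\|\varphi\|_m=1$. The left hand side of \eqref{eq:weak} is then at most $2^J$, so we may also assume that $n$ is large.

\emph{Step 1: an error representation.} We follow the exact equation up to time $s$ and the scheme afterwards. Let $X_s(z)$ be the right hand side of \eqref{eq:volterra} with both integrals restricted to $\{t(w)\leq s\}$. For each $z$ this is a continuous semimartingale in $s$ with $X_0(z)=g(z)$ and $X_s(z)=u(z)$ for $s\geq t(z)$. All its moments are bounded uniformly in $s$ and $z$. Let $\E_W$ denote expectation with respect to $W$, with $\Pi$ held fixed. We regard $\varphi$ as a function on $\X_s$ and $X_s$ as an element of $\X_s$, and we put
\[
F_s^k=Q^k_{\Pi_s}\varphi,\qquad H^k(s)=\E_WF^k_s(X_s).
\]
Then $|H^k|\leq1$, $H^k(1)=\E\,\varphi(u(\z))$, and $\E H^k(0)=\E\,\varphi(U^k(\z))$.

For $w\in Z$, $s=t(w)$, $F\colon\X_s\to\R$, and $y\in\R$ define
\[
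\chi_w[F](y)=\frac12\sum_\pm\E_WF\Bigl(X_s+y^2v(w)K_1(\cdot,w)\,b(w,u(w))\pm y\sqrt{v(w)}\,K_2(\cdot,w)\,\sigma(w,u(w))\Bigr).
\]
This expression is linear in $F$ and even in $y$. We abbreviate $\chi^k_w=\chi_w[F^k_{t(w)}]$ and note that this function depends only on $k$, $w$, and $\Pi_{t(w)}$.

Between the times of two consecutive nodes, $F^k_s$ is a fixed function with bounded first and second derivatives. By It\^o's formula, the increment of $H^k$ over such an interval $I$ equals $\int_{I\times S}\frac12(\chi_w^k)''(0)\,\lambda(w)\,\mu(\dd w)$. If $w$ is a node, then \eqref{eq:flow} gives $F^k_s=Q^k_{\{w\}}F^k_{t(w)}$ for $s$ slightly smaller than $t(w)$. Since $X_{t(w)}(w)=u(w)$, it follows that
\[
H^k(t(w)-)-H^k(t(w))=\tfrac1k\bigl(\chi^k_w(\sqrt k)-\chi^k_w(0)\bigr).
\]
Let $H^k_*=H^k(0)$ if $\tau=0$, and let $H_*^k=H^k(\tau-)$ otherwise. Adding up the increments gives
\[
H^k_*-H^k(1)=\sum_{w\in\Pi,\ t(w)\geq\tau}\frac{\chi^k_w(\sqrt k)-\chi^k_w(0)}k-\int_{\{t(w)\geq\tau\}}\tfrac12(\chi^k_w)''(0)\,\lambda(w)\,\mu(\dd w).
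\]
The condition $t(w)\geq\tau$ means that $t(w)$ is regular, so it depends only on $\Pi_{t(w)}$. The summands are bounded. By \eqref{eq:chi} and \eqref{eq:Fdiff} below, $(\chi_w^k)''(0)$ is also bounded when $t(w)$ is regular. Lemma~\ref{lem:comp} therefore yields
\begin{equation}\label{eq:rep}
\E H^k_*-\E\,\varphi(u(\z))=\E\int_{\{t(w)\geq\tau\}}e_k(w)\,\lambda(w)\,\mu(\dd w),
\end{equation}
where
\[
e_k(w)=\tfrac1k\bigl(\chi^k_w(\sqrt k)-\chi^k_w(0)\bigr)-\tfrac12(\chi^k_w)''(0).
\]

\emph{Step 2: the extrapolated local error.} Let $s=t(w)$ be regular and put $q=J\ell_0$. By \eqref{eq:kernel} and \eqref{eq:small}, for $|y|\leq\sqrt J$ the first two $y$-derivatives of the argument of $F$ in $\chi_w[F](y)$ have norms at most $Cn^{-3/2}(1+|u(w)|)$ and $Cn^{-3}(1+|u(w)|)$. The higher ones vanish. Moreover, $(\E_W|X_s|^p)^{1/p}\leq Cn^{J/p}$ for every $p\geq2$. The chain rule and H\"older's inequality with $p$ large give
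\begin{equation}\label{eq:chi}
\bigl|\chi_w[F]^{(i)}(y)\bigr|\leq C\,n^{1-3i/2}\,\|F\|_{2J+2,q},\qquad1\leq i\leq2J+2,\quad|y|\leq\sqrt J .
\end{equation}
Proposition~\ref{prop:diff} with $\delta=1$ gives
\begin{equation}\label{eq:Fdiff}
\|\Delta^jF^k_s\|_{2J+2,q}\leq C\,n^{1-j},\qquad j\geq0,\quad1\leq k\leq J-j .
\end{equation}
We expand the even function $\chi_w^k$ at zero. By \eqref{eq:chi} and \eqref{eq:Fdiff} with $j=0$,
\[
\Bigl|e_k(w)-\sum_{l=1}^{J-1}\frac{k^l}{(2l+2)!}\,\chi_w[F^k_s]^{(2l+2)}(0)\Bigr|\leq C\,n^{2-3(J+1)},\qquad k=1,\dots,J.
\]
It is essential that this sum has no term with $l=0$. For $1\leq l\leq J-1$, the identity $k\binom Jk=J\binom{J-1}{k-1}$ shows that
\[
G_l:=\sum_{k=1}^J\omega_k\,k^lF_s^k=(-1)^{J-1}J\,\Delta^{J-1}\bigl[k^{l-1}F^k_s\bigr]\Big|_{k=1}.
\]
In the product rule at most $l-1$ differences can fall on $k^{l-1}$, so at least $J-l$ fall on $F^k_s$. Thus $\|G_l\|_{2J+2,q}\leq Cn^{1-J+l}$ by \eqref{eq:Fdiff}. Using \eqref{eq:chi} for $F=G_l$, we conclude that
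\begin{equation}\label{eq:local}
\Bigl|\sum_{k=1}^J\omega_k\,e_k(w)\Bigr|\leq C\sum_{l=1}^{J-1}n^{1-3(l+1)}\,n^{1-J+l}+C\,n^{2-3(J+1)}\leq C\,n^{-J}.
\end{equation}

\emph{Step 3: conclusion.} We have $|\E H^k_*-\E\,\varphi(U^k(\z))|\leq2\,\P(\tau>0)$. By \eqref{eq:rep} and \eqref{eq:local}, the left hand side of \eqref{eq:weak} is at most
\[
C\,n^{-J}\,\E\int\lambda\,\dd\mu+2^{J+1}\,\P(\tau>0).
\]
Lemmas~\ref{lem:comp} and~\ref{lem:regular} bound this by $CNn^{-J}$, which proves \eqref{eq:weak}.
\end{proof}

\section{Monte Carlo methods}\label{sec:mc}

\subsection{Upper cost bounds}\label{sec:upper}

In the setting of Subsection~\ref{sec:setting} we also charge one unit for an evaluation of $g$, $K_1$, $K_2$, or $\rho$, for a sample from $\mu$ or from $\rho(z,\cdot)\mu$, and for a vector space operation in the range of $\varphi$. We use the following fact from \cite[Corollary~5.12]{CHJNW}. In a Banach space $E$ of type $p\in(1,2]$, the average of $M$ independent copies of a random variable of norm at most one differs from the mean by at most $C_{E,p}\,M^{1/p-1}$ in $L^2(\P;E)$.

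\begin{corollary}[Banach space valued expectations]\label{cor:mc}
In the setting of Subsection~\ref{sec:setting}, let $E$ be a Banach space of type $p\in(1,2]$ and let $\delta>0$. There are $m\in\N$ and $C<\infty$, depending only on $\delta$, $E$, $p$, and the data, with the following property. For all $\eps\in(0,1)$, all distinct $z_1,\dots,z_L\in Z$, and all $\varphi\colon(\R^d)^L\to E$ with $\|\varphi\|_m\leq1$, a suitable average $\mathcal A(\varphi)$ of independent copies of $\sum_{k=1}^J\omega_k\varphi(U^k(\z))$ satisfies
\[
\bigl\|\mathcal A(\varphi)-\E\,\varphi(u(\z))\bigr\|_{L^2(\P;E)}\leq\eps
\]
and has expected cost at most $C\,L^{6+6/\eta}\,\eps^{-p/(p-1)-\delta}$.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:mc}]
To generate the children of $z$, draw a Poisson number, with mean $n^3$, of samples from $\rho(z,\cdot)\mu$, and keep those with $\kappa(z,w)>0$. Sorting the nodes, computing the weights, and running \eqref{eq:scheme} for $k=1,\dots,J$ takes at most $C(\#V)^2$ operations. By Lemma~\ref{lem:comp}, one copy therefore has expected cost at most $Cn^{6+6/\eta}$.

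Choose $J\geq3+3/\eta+(6+6/\eta)/\delta$ and let $m$ be as in Theorem~\ref{thm:weak}. By the Hahn--Banach theorem, \eqref{eq:weak} also holds for $E$-valued $\varphi$. Hence the bias is at most $\eps/2$ for some $n\geq\max\{2,L\}$ with $n^{6+6/\eta}\leq CL^{6+6/\eta}\eps^{-\delta}$. Each copy has norm at most $2^J$, so $C\eps^{-p/(p-1)}$ copies make the statistical error at most $\eps/2$.
\end{proof}

Smoothness of the test function can be traded for smoothness of the law. The hypothesis of the next result holds, for instance, if $u(\z)$ is nondegenerate in the sense of Malliavin calculus \cite[Proposition~2.1.5]{Nualart}.

\begin{corollary}[Densities]\label{cor:density}
In the setting of Subsection~\ref{sec:setting}, fix distinct $z_1,\dots,z_L\in Z$ and assume that $u(\z)$ has a density which belongs to the Sobolev space $H^a(\R^{dL})$ for every $a\geq0$. Then, for all $a\geq0$ and $\delta>0$, this density can be approximated with error $\eps$ in $L^2(\P;H^a)$ at expected cost $O(\eps^{-2-\delta})$ as $\eps\to0$.
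\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:density}]
For $h\in(0,1)$ and $x\in\R^{dL}$ let $\varphi_h(x)\in H^a$ be the function with Fourier transform $y\mapsto e^{-\mathrm{i}x\cdot y}\one_{[-1/h,1/h]^{dL}}(y)$. It is a translate of a product of sinc functions. Then $\E\,\varphi_h(u(\z))$ is a Fourier truncation of the density, and its error in $H^a$ is $O(h^r)$ for every $r$. Let $m$ be given by Corollary~\ref{cor:mc} for $E=H^a$, $p=2$, and $\delta/2$. We have $\|\varphi_h\|_m\leq Ch^{-m-a-dL}$. Take $h$ to be a small multiple of $\eps^{1/r}$ and apply Corollary~\ref{cor:mc} to $\varphi_h/\|\varphi_h\|_m$. The cost is $O((\eps\,h^{m+a+dL})^{-2-\delta/2})$, which is $O(\eps^{-2-\delta})$ if $r$ is large. The output is the list of translations and weights.
\end{proof}

By the Sobolev embedding theorem the same bound holds for every H\"older norm.

\subsection{Applications to SPDEs}\label{sec:examples}

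The next lemma verifies \eqref{eq:kernel} for kernels with power singularities. The torus $\T^0$ is a single point.

\begin{lemma}[Admissible kernels]\label{lem:admissible}
Let $\mathfrak d\in\N_0$, let $S=\T^{\mathfrak d}$ with Lebesgue measure, and let $\beta>0$ and $0<\vartheta<\mathfrak d+\beta$. Let $K_1,K_2$ be measurable, vanish for $s\geq t$, and satisfy
\begin{equation}\label{eq:admissible}
\bigl(|K_1|+|K_2|^2\bigr)\bigl((t,x),(s,y)\bigr)\leq C\,\bigl((t-s)^{1/\beta}+\operatorname{dist}(x,y)\bigr)^{-\vartheta}
\end{equation}
for $s<t$. Then, after changing $K_i(z,\cdot)$ on null sets, \eqref{eq:kernel} holds with $\eta=1-\vartheta/(\mathfrak d+\beta)$, with some $c$, and with a density $\rho$ which can be evaluated and sampled at bounded cost.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:admissible}]
Put $\alpha=1-\eta$. Let $r_0,\dots,r_{\mathfrak d}\in[0,1/2]$ be the distances modulo one between the coordinates of $z$ and $w$. Define $\rho(z,w)=\prod_{i=0}^{\mathfrak d}\eta\,(2r_i)^{-\alpha}$, and set $\rho$, $K_1$, and $K_2$ to zero where some $r_i$ vanishes. Then $\rho(z,\cdot)$ is the density of the point obtained by adding to each coordinate of $z$, modulo one, an independent copy of $\pm\frac12\Theta^{1/\eta}$. Here the sign is fair and $\Theta$ is uniform on $[0,1]$. The second condition in \eqref{eq:kernel} holds because $\alpha(1+\eta)<1$. The third holds because $r_0\cdots r_{\mathfrak d}\leq((t-s)^{1/\beta}+\operatorname{dist}(x,y))^{\beta+\mathfrak d}$.
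\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:intro}]
For $|x|\leq1/2$ and $t\in(0,1]$ the periodic heat kernel satisfies
\[
G_t(x)=\sum_{j\in\mathbb Z}(4\pi t)^{-1/2}e^{-(x+j)^2/(4t)}\leq C\,t^{-1/2}e^{-x^2/(4t)}\leq C\,(\sqrt t+|x|)^{-1}.
\]
The mild form of \eqref{eq:she} is \eqref{eq:volterra} with $g(t,x)=u_0(x)$, with both kernels equal to $G_{t-s}(x-y)\one_{\{s<t\}}$, and with drift coefficient $b(u)+u_0''(y)$. Lemma~\ref{lem:admissible} applies with $\mathfrak d=1$ and $\beta=\vartheta=2$, so that $\eta=1/3$.

It remains to avoid the infinite series. Restricting it to $|j|\leq\Lambda$, where $\Lambda\in\N$, lowers the kernel by at most $Ce^{-\Lambda}$ and leaves the data unchanged. By the It\^o isometry and the contraction estimate following \eqref{eq:holder}, the corresponding solution $\tilde u$ satisfies $\sup_z\|u(z)-\tilde u(z)\|_{L^2}\leq Ce^{-\Lambda}$. Hence $|\E\,\varphi(u(\z))-\E\,\varphi(\tilde u(\z))|\leq CLe^{-\Lambda}\leq\eps/2$ for some $\Lambda\leq C+\log(L/\eps)$. We apply Corollary~\ref{cor:mc} to $\tilde u$ with $E=\R$, $p=2$, $\eps/2$, and $\delta/2$. Each kernel evaluation takes $O(\Lambda)$ operations, which gives the asserted cost.
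\end{proof}

The standard bounds for Green's functions give \eqref{eq:admissible} in many other cases. Corollary~\ref{cor:mc} then yields the cost $O(\eps^{-2-\delta})$ for real-valued $\varphi$, in the cost model of Subsection~\ref{sec:upper}. Examples are:
\begin{itemize}
\item stochastic Volterra equations with kernels bounded by $C(t-s)^{H-1/2}$ for any $H\in(0,1/2)$ (take $\mathfrak d=0$, $\beta=1$, $\vartheta=1-2H$); for the $H$-dependent cost of Euler-type multilevel methods see Richard, Tan, \& Yang~\cite{RTY};
\item the stochastic wave equation on $\T$, whose Green's function is bounded;
\item the equation $\partial_tu=-\Delta_x^2u+b(u)+\sigma(u)\dot W$ on $\T^{\mathfrak d}$ for $\mathfrak d\in\{1,2,3\}$, where $\Delta_x$ is the Laplacian (take $\beta=4$, $\vartheta=2\mathfrak d$).
\end{itemize}
Since systems are allowed, the test function may also depend on integrals $\int f(w,u(w))\,\mu(\dd w)$, where $f$ satisfies the same assumptions as $b$. Such an integral is the final value of an additional component with kernel $\one_{\{t(w)<t(z)\}}$.

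\subsection{Lower cost bounds}

The final result follows Bakhvalov's method of random signs. See Creutzig, Dereich, M\"uller-Gronbach, \& Ritter~\cite{CDMR} for its use with Lipschitz functionals in infinite dimensions.

\begin{proposition}\label{prop:lower}
Let $u$ solve \eqref{eq:she} with $u_0=0$, $b=0$, and $\sigma=1$, and let $m\in\N$. There is $c_m>0$ with the following property. Let $L\in\N$ and $z_l=(1,l/L)$, $l=1,\dots,L$. Let $\mathcal A$ be a randomised, possibly adaptive algorithm which accesses $\varphi$ through point evaluations, and whose expected number of evaluations is at most $2^{L-1}$ whenever $\|\varphi\|_m\leq1$. Then
\[
\sup_{\|\varphi\|_m\leq1}\bigl\|\mathcal A(\varphi)-\E\,\varphi(u(\z))\bigr\|_{L^2(\P)}\geq c_m\,L^{-3m}\,2^{-L/2}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
The vector $u(\z)$ is centred Gaussian. Its covariance matrix $\Sigma$ is circulant, with eigenvalues
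\[
L\sum_{j\equiv i\ (\mathrm{mod}\ L)}\int_0^1e^{-8\pi^2j^2s}\,\dd s\geq\frac1{CL},\qquad i=1,\dots,L.
\]
Let $f_1,\dots,f_L$ be the coordinates of the map $x\mapsto\Sigma^{-1/2}x$. Then $|f_l(x)|\leq CL\max_i|x_i|$, and the variables $f_l(u(\z))$ are independent and standard normal. Fix a smooth $\psi\colon\R\to[0,1]$ which equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For $e\in\{-1,1\}^L$ put $\varphi_e(x)=\prod_{l=1}^L\psi(2Le_lf_l(x))$. The sets $\{\varphi_e\neq0\}$ are disjoint, and
\[
\E\,\varphi_e(u(\z))\geq2^{-L}\bigl(1-\tfrac1{2L}\bigr)^L\geq2^{-L-1}.
\]
There is a constant $C_m$ such that, with $B=C_mL^{3m}$, the function $\varphi=B^{-1}\sum_e\varsigma_e\varphi_e$ satisfies $\|\varphi\|_m\leq1$ for all signs $\varsigma_e$.

Choose the signs independently and uniformly at random. Each evaluation of $\varphi$ reveals at most one of them, so on average at least $2^{L-1}$ signs stay hidden. Given the revealed signs and the internal randomness of the algorithm, the hidden signs are still independent and uniform. The mean square error, averaged over the signs, is therefore at least $B^{-2}\,2^{-2L-2}\,2^{L-1}$. This bound is attained or exceeded by some choice of signs.
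\end{proof}

To obtain the last assertion of Theorem~\ref{thm:intro}, take $\eps=\frac12c_mL^{-3m}2^{-L/2}$. If $\theta<2$, then $CL^C\eps^{-\theta}\leq2^{L-1}$ for large $L$. By Proposition~\ref{prop:lower}, no algorithm of this cost achieves the error $\eps$.

\end{document}
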